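\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\begin{document}

\title{Spectral determinants of quantum curves from tetrahedral weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A quantum curve is a sum of Weyl exponentials labelled by points of a convex polygon. To each triangle in a triangulation of the polygon we assign the tetrahedral Boltzmann weight of Kashaev, Luo and Vartanov, and we show that these weights determine the logarithm of the spectral determinant up to an exponentially small error. The answer is a cubic polynomial whose constant term is a sum of constant map contributions, one for each triangle. This proves the perturbative formulas conjectured by Grassi, Hatsuda and Mari\~no for local $\mathbb P^2$ and by Hatsuda for three-term operators. The same argument proves the Airy formula for the ABJM partition function, with its conjectured prefactor, at every level $k>0$ and with imaginary masses.
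\end{abstract}

\maketitle

\section{Introduction}

The partition function of ABJM theory \cite{ABJM} on the three-sphere was reduced to a matrix integral by Kapustin, Willett and Yaakov \cite{KWY}. Fuji, Hirano and Moriyama \cite{FHM} resummed its genus expansion into an Airy function. Mari\~no and Putrov \cite{MP} explained this by rewriting the integral as a Fermi gas, whose grand potential is, to all orders of a formal WKB expansion, a cubic polynomial in the chemical potential. The constant term of this polynomial is the delicate one, since it receives contributions at every order. Hanada, Honda, Honma, Nishimura, Shiba and Yoshida \cite{H+} identified it numerically with the constant map contribution of topological string theory, which Hatsuda and Okuyama \cite{HO} put in the form
\begin{equation}\label{Ac}
A_c(k)=\frac{2\zeta(3)}{\pi^2k}\Bigl(1-\frac{k^3}{16}\Bigr)+\frac{k^2}{\pi^2}\int_0^\infty\frac{x\log(1-e^{-2x})}{e^{kx}-1}\,dx .
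\end{equation}
A version with masses was conjectured by Nosaka \cite{N}. The same function appears in the conjectures of Grassi, Hatsuda and Mari\~no \cite{GHM} on the spectral determinants of quantized mirror curves, and in their extensions by Hatsuda \cite{Ha} and by Codesido, Grassi and Mari\~no \cite{CGM}.

On the mathematical side, Kashaev and Mari\~no \cite{KM} proved that the relevant operators are of trace class and expressed the kernels of three-term operators through Faddeev's quantum dilogarithm. Laptev, Schimmer and Takhtajan \cite{LST} proved the leading term of Weyl's law for local $\mathbb P^2$, local $\mathbb P^1\times\mathbb P^1$ and related operators. Further physical arguments for the constant have been based on conjectural bilinear relations (Kubo, Nosaka and Pang) and on equivariant fixed point formulas (Cassia and Hristov). To our knowledge, the conjectured constant terms have not been proved.

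Our aim is to prove these formulas by means of local weights which also occur in three-dimensional topology. Kashaev, Luo and Vartanov \cite{KLV} assign to a shaped tetrahedron a product of three hyperbolic gamma functions. This weight has the symmetry of the tetrahedron, it is gauge invariant, and positivity of the dihedral angles makes the resulting state integrals converge; see \cite{AK} for the related Teichm\"uller TQFT and \cite{W} for recent work on the asymptotics. We show that the same weight is the Laplace transform of the local density of a Fermi gas near a corner of its Fermi surface. The Laplace variables play the role of dihedral angles, and the transform converges when they are positive. Summing over the corners and continuing to zero angles gives the cubic polynomial. The splitting into corners is in the spirit of \cite{MP}, and the summation is modelled on Brion's formula \cite{Br}.

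We now give the definitions and state the results.

\subsection{Polygons, heights, and grand potentials}
Let $\hat x,\hat p$ be the position and momentum operators in $H=L^2(\R)$, with $[\hat x,\hat p]=\ii\hbar$ and $\hbar>0$. For $v=(v',v'')\in\R^2$ put $\hat v=v'\hat x+v''\hat p$. An affine function $\ell(z)=v\cdot z+\lambda$ of $z=(x,p)$ gives the self-adjoint operator $\hat\ell=\hat v+\lambda$.

Let $v_1,\dots,v_n\in\R^2$ be distinct points whose convex hull is a polygon with the origin in its interior. We assume that each $v_m$ is either a vertex or an interior point of the polygon, and we let $I$ be the set of indices of interior points. Given \emph{heights} $w\in\R^n$ and $\mu\ge0$, put
\begin{equation}\label{ops}
\ell_m(z)=v_m\cdot z+\mu w_m,\qquad O=\sum_{m=1}^ne^{\hat\ell_m},\qquad O^\partial=\sum_{m\notin I}e^{\hat\ell_m},
\end{equation}
where the sums are sums of quadratic forms. The \emph{grand potential} is
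\begin{equation}
J(\mu)=\log\det\bigl((O^\partial)^{-1/2}\,O\,(O^\partial)^{-1/2}\bigr).
\end{equation}
We shall see that this is a Fredholm determinant. If the only interior point is the origin, with height $1$, and the other heights vanish, then $J(\mu)=\log\det(1+e^\mu(O^\partial)^{-1})$.

The heights are called \emph{generic} if, for every $z$, the maximum of $v_m\cdot z+w_m$ is attained by at most three indices, and never by three collinear points, and if the same holds for the maximum over $m\notin I$. The triples which occur form two triangulations $\cT$ and $\cT^\partial$ of the polygon. We write $z_T$ for the point at which the three functions of a triple $T$ coincide.

\subsection{Triangles and their Boltzmann weights}
For a triangle $T=\{j,k,m\}$ put
\[
\beta=\beta_T=\frac{\hbar}{\pi}\operatorname{Area}(T),\qquad b=\sqrt\beta .
\]
Every $u\in\C^2$ can be written uniquely as $u=\sum_{l\in T}\theta_lv_l$ with $\sum_{l\in T}\theta_l=0$. We call $\theta_l=\theta_l(u)$ the \emph{angles} of $u$, and define the \emph{Boltzmann weights}
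\begin{equation}\label{weight}
B_m(T,u)=\frac1b\,S_b(b\theta_j)\,S_b(b\theta_k)\,S_b(b+b\theta_m)=\frac{\mathcal B(b\theta_j,b\theta_k)}{2b\sin\pi(\theta_j+\theta_k)} .
\end{equation}
Here $S_b$ is the hyperbolic gamma function (see the Appendix), and
\[
\mathcal B(x,y)=S_b(x)\,S_b(y)\,S_b(b+b^{-1}-x-y)
\]
is the tetrahedral weight of \cite{KLV}. For $m\notin T$ we set $B_m(T,u)=0$.

\subsection{The asymptotic formula}
Fix $u\in\R^2$ whose angles are non-zero in all triangles. For a triangle $T$ put
\[
W=\sum_{l\in T}w_l\theta_l,\qquad N_2=\sum_{l\in T}\theta_l^2,\qquad N_3=\prod_{l\in T}\theta_l,\qquad w_T=\sum_{l\in T}w_l,
\]
and
\begin{equation}\label{FT}
F_T(\mu)=\frac{W^3}{24\pi^2\beta N_3}\,\mu^3+\Bigl(\frac{N_2W}{48\beta N_3}-\frac{\beta w_T}{24}\Bigr)\mu .
\end{equation}
The symbol $\sum^\pm_T$ will mean the sum over $T\in\cT$ minus the sum over $T\in\cT^\partial$. Our main result is as follows.

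\begin{theorem}\label{main}
For generic heights and any $\hbar>0$ there is $\delta>0$ such that, as $\mu\to+\infty$,
\[
J(\mu)=\sum\nolimits_T^\pm\Bigl(F_T(\mu)+\frac14A_c(2\beta_T)\Bigr)+O(e^{-\delta\mu}).
\]
In particular, the sum does not depend on $u$.
\end{theorem}

The conjectures recalled above concern a positive trace class operator $\rho$ and the numbers $Z(N)$ defined by $\det(1+\kappa\rho)=\sum_NZ(N)\kappa^N$.

\begin{theorem}\label{airy}
In each of the two cases below there is $\delta>0$ such that
\begin{align}
\log\det(1+e^\mu\rho)&=\frac{\mathsf C}{3}\mu^3+\mathsf B\mu+\mathsf A+O(e^{-\delta\mu}),&&\mu\to+\infty,\label{cubic}\\
Z(N)&=e^{\mathsf A}\,\mathsf C^{-1/3}\Ai\bigl(\mathsf C^{-1/3}(N-\mathsf B)\bigr)\bigl(1+O(e^{-\delta\sqrt N})\bigr),&&N\to\infty.\label{ZN}
\end{align}
\textup{(i)} $\rho=(e^{\hat x}+e^{\hat p}+e^{-r\hat x-s\hat p})^{-1}$ with $r,s,\hbar>0$. Writing $\Delta=r+s+1$,
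\begin{gather*}
\mathsf C=\frac{\Delta^2}{4\pi rs\hbar},\qquad \mathsf B=\frac{\pi(r^2+rs+s^2+\Delta)}{12rs\hbar}-\frac{\Delta\hbar}{48\pi},\\
\mathsf A=\frac14\Bigl(A_c\bigl(\tfrac\hbar\pi\bigr)+A_c\bigl(\tfrac{r\hbar}\pi\bigr)+A_c\bigl(\tfrac{s\hbar}\pi\bigr)-A_c\bigl(\tfrac{\Delta\hbar}\pi\bigr)\Bigr).
\end{gather*}
\textup{(ii)} $\rho=f_\alpha(\hat x)^{1/2}f_{\alpha'}(\hat p)f_\alpha(\hat x)^{1/2}$, where $f_\alpha(x)=e^{-\alpha x/2}/(2\cosh\frac x2)$, with $\alpha,\alpha'\in(-1,1)$ and $\hbar=2\pi k>0$. Here
\begin{gather*}
\mathsf C=\frac{2}{\pi^2k(1-\alpha^2)(1-\alpha'^2)},\qquad \mathsf B=\frac{2+\alpha^2+\alpha'^2}{6k(1-\alpha^2)(1-\alpha'^2)}+\frac k{24},\\
\mathsf A=\frac14\sum_\pm\Bigl(A_c\bigl(k(1\pm\alpha)\bigr)+A_c\bigl(k(1\pm\alpha')\bigr)\Bigr).
\end{gather*}
\end{theorem}

Case (i) is the formula of \cite{Ha}, and for $r=s=1$ that of \cite{GHM} for local $\mathbb P^2$. Case (ii) is the formula of \cite{N}, and for $\alpha=\alpha'=0$ the Airy formula of \cite{FHM,MP,H+}, with $\mathsf A=A_c(k)$. The full conjecture of \cite{GHM} also predicts the exponentially small terms. We bound these terms but do not identify them.

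Theorem~\ref{main} is proved in Section~\ref{s:proof}, using an integral formula for the weights which is derived in Section~\ref{s:weight}. Section~\ref{s:ex} treats examples, including \eqref{cubic} in case (i). Section~\ref{s:abjm} proves \eqref{cubic} in case (ii), and Section~\ref{s:airy} deduces \eqref{ZN}. The Appendix collects the properties of the special functions that we use.

\section{Proof of Theorem~\ref{main}}\label{s:proof}

The letters $C,c,\delta$ denote positive constants which may change from line to line. Unless stated otherwise, they do not depend on $z$, on $\mu$, or on $\hbar\in(0,\hbar_1]$, where $\hbar_1$ is arbitrary but fixed. The sign $\doteq$ means equality up to a constant of modulus one, and $d\omega(z)=dz/2\pi\hbar$.

Let $\cS\subset H$ be the dense space of vectors $\psi$ for which $y\mapsto e^{\ii\hat y}\psi$ extends to an entire function on $\C^2$. All the operators $e^{\hat v}$ preserve $\cS$, and on $\cS$ we have $e^{\hat u}e^{\hat v}=e^{\ii\hbar u\wedge v/2}e^{\hat u+\hat v}$. The normalized coherent states $\psi_z\in\cS$ satisfy, for real $u$,
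\begin{equation}\label{coh}
\begin{gathered}
\int|\psi_z\rangle\langle\psi_z|\,d\omega=1,\qquad\int(u\cdot z)\,|\psi_z\rangle\langle\psi_z|\,d\omega=\hat u,\\
e^{\hat u}\psi_z\doteq e^{u\cdot z+\hbar|u|^2/2}\,\psi_{z+\hbar u}.
\end{gathered}
\end{equation}
By the last identity, for every bounded operator $X$ from $H$ to a Hilbert space,
\begin{equation}\label{laplace}
\int\|X\psi_z\|^2e^{u\cdot z}\,d\omega=e^{\hbar|u|^2/4}\int\|Xe^{\hat u/2}\psi_z\|^2\,d\omega .
\end{equation}

A \emph{system} consists of a linear subspace $L\subset\R^n$ and affine functions $\ell_m(z)=v_m\cdot z+\lambda_m$, $1\le m\le n$. Its \emph{core} is the set of vectors $(e^{\hat\ell_m/2}\chi_m)_m\in H^n$ with $(\chi_m)_m\in L\otimes\cS$. Let $V(L,\ell)$ be the closure of the core and $P$ the orthogonal projection onto it. Write $\varphi_{z,m}\in H^n$ for the vector $\psi_z$ placed in the $m$-th component. The \emph{densities} of the system are
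\[
\pi_m(z)=\langle\varphi_{z,m},P\varphi_{z,m}\rangle\in[0,1].
\]
Adding one affine function to all the $\ell_m$ multiplies the components of $V(L,\ell)$ by phases, so it does not change the densities. This is our form of \emph{gauge invariance}. Since phase space translations are unitary, $\pi_m(z)$ depends on $z$ and the $\lambda_l$ only through the differences $\ell_j(z)-\ell_k(z)$. All constants in the next five lemmas are independent of the $\lambda_l$.

\begin{lemma}\label{l:dual}
$V(L,\ell)^\perp=V(L^\perp,-\ell)$.
\end{lemma}
\begin{proof}
The two cores are orthogonal. Let $g_\sigma$ be the centred Gaussian probability density of variance $\sigma$ on $\R^2$, and put
\[
M_v=\int g_\sigma(y)\,e^{-\hbar v\wedge y}e^{\ii\hat y}\,dy .
\]
Then $M_v$ maps $H$ into $\cS$, $M_v^*=M_{-v}$, $M_v\to1$ strongly as $\sigma\to0$, and $e^{\hat v}M_0=M_ve^{\hat v}$ on the domain of $e^{\hat v}$.

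Let $\xi\perp V(L^\perp,-\ell)$, and put $\chi_m=e^{-\hat\ell_m/2}M_{v_m/2}\,\xi_m\in\cS$. For $a\in L^\perp$ and $\chi\in\cS$,
\[
\sum_ma_m\langle\chi,\chi_m\rangle=\sum_ma_m\langle e^{-\hat\ell_m/2}M_0\chi,\xi_m\rangle=0 .
\]
Hence $(M_{v_m/2}\,\xi_m)_m$ lies in the core of $V(L,\ell)$, and it tends to $\xi$.
\end{proof}

The next lemma is an estimate of Combes--Thomas type \cite{CT}.

\begin{lemma}\label{l:ct}
There is $\varepsilon>0$ such that, for $|u|\le\varepsilon$, the projection $P$ preserves the domain of $e^{\hat u}$ and $\|e^{\hat u}P\xi\|\le2\|e^{\hat u}\xi\|$. Moreover,
\begin{equation}\label{ct}
\sum_j\int|\langle\varphi_{y,j},P\varphi_{z,m}\rangle|^2e^{\delta|y-z|}\,d\omega(y)\le C .
\end{equation}
\end{lemma}
\begin{proof}
Put $\Lambda=\diag(e^{-\hbar u\wedge v_m/2})$. For real $t$, the operator $e^{\ii t\hat u}Pe^{-\ii t\hat u}$ is the orthogonal projection onto $\Lambda^tV(L,\ell)$, that is,
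\[
Q(t)=\Lambda^tP\,(P\Lambda^{2t}P+1-P)^{-1}P\Lambda^t .
\]
Choose $\varepsilon$ so that $\hbar|u\wedge v_m|\le\frac12$ for all $m$. Then $Q$ is holomorphic in a neighbourhood of the strip $|\im t|\le1$, and $\|Q(t)\|\le2$ for imaginary $t$ in this strip. Real shifts of $t$ conjugate $Q$ by unitary operators, so the bound holds in the whole strip. Continuing $e^{\ii t\hat u}P\xi=Q(t)e^{\ii t\hat u}\xi$ to $t=-\ii$ proves the first assertion. By \eqref{laplace} and \eqref{coh}, the sum in \eqref{ct} with the weight $e^{2u\cdot(y-z)}$ is bounded. Adding these bounds for $u=(\pm\varepsilon,0),(0,\pm\varepsilon)$ gives \eqref{ct}.
\end{proof}

\begin{lemma}\label{l:var}
Replace $\ell_m$ by $\ell_m+t\dot\ell_m$, where the linear part of $\dot\ell_m$ is a multiple of $v_m$, and let $2D$ be the diagonal operator whose entries are the quantizations of the $\dot\ell_m$. Then, at $t=0$ and with $\varphi=\varphi_{z,m}$,
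\[
\partial_t\pi_m(z)=2\re\langle(1-P)\varphi,DP\varphi\rangle .
\]
\end{lemma}
\begin{proof}
Put $\xi=P\varphi$ and $\eta=(1-P)\varphi$, and let $P_t$ be the projection of the deformed system. For small $t$, both vectors are in the domain of $e^{\pm tD}$ by Lemma~\ref{l:ct}. Pairing with the cores and using Lemma~\ref{l:dual}, we see that $P_te^{tD}\xi=e^{tD}\xi$ and $P_te^{-tD}\eta=0$. Since $\varphi=e^{tD}\xi+e^{-tD}\eta-tD(\xi-\eta)+O(t^2)$, we get
\[
P_t\varphi=\xi+tD\xi-tP_tD(\xi-\eta)+O(t^2).
\]
The vectors $\varphi_{z,m}$ span a dense subspace, so $P_t\to P$ strongly. Thus the derivative of $P_t\varphi$ is $(1-P)D\xi+PD\eta$.
\end{proof}

\begin{lemma}\label{l:loc}
Let $j\notin K\subset\{1,\dots,n\}$ and $d\ge0$. Each of the following operations changes the densities at the point $z$ by at most $Ce^{-\delta d}$.
\begin{enumerate}
\item[(a)] \textup{Deletion of $j$.} If a relation $\chi_j=\sum_{k\in K}a_k\chi_k$ holds on $L$, and $\ell_k(z)\ge\ell_j(z)+d$ for $k\in K$, replace $L$ by its image $L'$ under the map which sets the $j$-th coordinate to zero.
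\item[(b)] \textup{Contraction of $j$.} If $L$ contains a vector with support $\{j\}\cup K$, and $\ell_k(z)\le\ell_j(z)-d$ for $k\in K$, replace $L$ by the sum of $L\cap\{\chi_j=0\}$ and the $j$-th coordinate axis.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma~\ref{l:dual}, (b) is (a) applied to $(L^\perp,-\ell)$. To prove (a), let $\xi=P\varphi_{z,m}$. For all $\chi\in\cS$ we have
\[
\langle\chi,\xi_j\rangle=\sum_{k\in K}a_kc_k\langle e^{(\hat\ell_j-\hat\ell_k)/2}\chi,\xi_k\rangle,\qquad|c_k|=1,
\]
because this relation holds on the core. Take $\chi=\psi_y$. For $|y-z|\le cd$ we have $\ell_j(y)-\ell_k(y)\le-d/2$, so by \eqref{coh} the integral of $|\langle\psi_y,\xi_j\rangle|^2$ over this disc is at most $Ce^{-d/2}$. The integral over its complement is at most $Ce^{-\delta d}$ by \eqref{ct}. Thus $\|\xi_j\|\le Ce^{-\delta d}$.

Now replace $\ell_j$ by $\ell_j-t$, and let $P_t$ be the new projection. By Lemma~\ref{l:var} and the bound just proved, $|\partial_t\pi_m(z)|\le Ce^{-\delta(d+t)}$. It remains to see that $P_t$ tends strongly to the projection of $L'$ as $t\to\infty$. A vector in the core of $V(L',\ell)$ is within $O(e^{-t/2})$ of the range of $P_t$. The space $L'^\perp$ is spanned by $L^\perp\cap\{\chi_j=0\}$ and the $j$-th axis. Core vectors coming from the first subspace lie in $\ker P_t$. Those coming from the axis are within $O(e^{-t/2})$ of $\ker P_t$, because the given relation is an element of $L^\perp$. Lemma~\ref{l:dual} now gives the convergence.
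\end{proof}

\begin{lemma}\label{l:cl}
Let $\Pi(z)$ be the orthogonal projection of $\R^n$ onto $\{(e^{\ell_m(z)/2}a_m)_m:a\in L\}$, and let $q_m=\Pi_{mm}$. Then
\[
\Bigl|\pi_m(z)-q_m(z)-\frac\hbar4(\partial_x^2+\partial_p^2)q_m(z)\Bigr|\le C\hbar^{3/2}.
\]
\end{lemma}
\begin{proof}
Put $\Pi=\Pi(z)$, $\varphi=\varphi_{z,m}$, $D=\frac12\diag(\hat v_l-v_l\cdot z)$ and $U=e^D\Pi+e^{-D}(1-\Pi)$. Then $PU\chi=e^D\Pi\chi$ for $\chi\in\cS^n$. Write $U=1+U_1+U_2+\cdots$ according to the degree in $D$, and take $\chi=(1-U_1-U_2+U_1^2)\varphi$. Each factor $D$ acting on $\varphi$ costs $O(\hbar^{1/2})$, so $U\chi=\varphi+O(\hbar^{3/2})$. Hence
\[
P\varphi=(\Pi+R_1(D)+R_2(D))\varphi+O(\hbar^{3/2}),
\]
where $R_i$ is a universal real non-commutative polynomial in $\Pi$ and $D$, of degree $i$ in $D$. The same computation with $\frac12\diag(v_l\cdot y)$ in place of $D$ gives the Taylor expansion of $\Pi(z+y)$. In the state $\psi_z$, the operator $\hat u-u\cdot z$ has mean zero, and the mean of $(\hat u-u\cdot z)(\hat v-v\cdot z)$ has real part $\hbar\,u\cdot v/2$. Taking the real part of $\langle\varphi,P\varphi\rangle$ proves the lemma.
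\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We use the functions \eqref{ops}. For a set of indices $K$, let $L^K$ be the line spanned by its indicator vector. Denote by $\pi_m$, $\pi_m^\partial$ and $\pi_m^T$ the densities for $K=\{1,\dots,n\}$, for the complement of $I$, and for a triangle $T$. For $s\le0$, let $\pi^s_m$ be $\pi_m$ with $s$ added to every $\ell_l$, $l\in I$. Put $h^s_m=\pi^s_m-\pi_m^\partial$ and $h_m=\pi_m-\pi^\partial_m$.

\smallskip
\emph{Step 1: the determinant.} For $\chi\in\cS$, the function $v\mapsto\log\|e^{\hat v}\chi\|$ is convex, by the Weyl relations and H\"older's inequality on each line. The operators $M_v$ show that $\cS$ is a core for both quadratic forms in \eqref{ops}. It follows that $O$ and $O^\partial$ have the same form domain and bounded inverses. Consequently $V(L^{\{1,\dots,n\}},\ell)$ is the image of this domain, and $P_{mm}=e^{\hat\ell_m/2}O^{-1}e^{\hat\ell_m/2}$.

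Let $X_m=e^{\hat\ell_m/2}(O^\partial)^{-1/2}$ for $m\in I$. Since $O^\partial\ge e^{\hat\ell_k}$ for each $k\notin I$,
\[
\|X_m^*\psi_z\|^2\le C\exp\bigl(\ell_m(z)-\max_{k\notin I}\ell_k(z)\bigr)\le Ce^{C\mu-c|z|}.
\]
So $X=\sum_{m\in I}X_m^*X_m$ is of trace class, and $J=\log\det(1+X)$. Differentiating $\log\det(1+e^sX)$ in $s$, we obtain
\begin{equation}\label{Jint}
J=\int_{-\infty}^0\int\sum_{m\in I}h_m^s\,d\omega\,ds .
\end{equation}
Deleting the indices in $I$ one after another, we get from Lemma~\ref{l:loc}
\begin{equation}\label{decay}
|h_m^s(z)|\le Ce^{C\mu-\delta(|z|+|s|)}\qquad\text{for all }m .
\end{equation}

\smallskip
\emph{Step 2: the variation.} We claim that under a deformation as in Lemma~\ref{l:var},
\begin{equation}\label{Jvar}
\partial_tJ=\sum_{j=1}^n\int\dot\ell_j\,h_j\,d\omega .
\end{equation}
Let $P$ be the projection at the parameter $s$. For $m\in I$ we have $\|P\varphi_{z,m}\|^2=h_m^s(z)$. By \eqref{ct} and the Cauchy--Schwarz inequality,
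\[
\sum_j\int(1+|y|)^2|\langle\varphi_{y,j},P\varphi_{z,m}\rangle|^2\,d\omega(y)\le C(1+|z|)^2h_m^s(z)^{1/2}.
\]
By \eqref{decay} this decays exponentially in $|z|+|s|$, locally uniformly in $t$. We may therefore differentiate \eqref{Jint} under the integral signs and change the order of the integrations below. Let $E$ be the projection onto the components in $I$. Lemma~\ref{l:var} and \eqref{coh} give
\begin{align*}
\sum_{m\in I}\int\partial_t\pi_m^s\,d\omega
&=\re\sum_{m\in I}\sum_j\iint\dot\ell_j(y)\,\langle(1-P)\varphi_{z,m},\varphi_{y,j}\rangle\langle\varphi_{y,j},P\varphi_{z,m}\rangle\,d\omega(y)\,d\omega(z)\\
&=\re\sum_j\int\dot\ell_j(y)\,\langle\varphi_{y,j},PE(1-P)\varphi_{y,j}\rangle\,d\omega(y)
=\sum_j\int\dot\ell_j\,\partial_s\pi_j^s\,d\omega .
\end{align*}
Integration over $s$ proves \eqref{Jvar}.

Multiplying all the $v_m$ by $t$ is equivalent to multiplying $\hbar$ by $t^2$. So \eqref{Jvar} yields
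\begin{equation}\label{two}
\partial_\mu J=\sum_mw_m\int h_m\,d\omega,\qquad\hbar\,\partial_\hbar J=\frac12\sum_m\int(v_m\cdot z)\,h_m\,d\omega .
\end{equation}

\smallskip
\emph{Step 3: localization.} For each pair $j<k$ choose a non-zero vector $y_{jk}$ orthogonal to $v_j-v_k$, and let $\nabla$ be the product of the difference operators $f(z)\mapsto f(z+y_{jk})-f(z)$. It annihilates the densities of every $L^{\{j,k\}}$, because they depend only on $\ell_j(z)-\ell_k(z)$.

Consider the difference between the largest and the third largest of the numbers $\ell_m(z)$. It is a continuous, piecewise linear, positively homogeneous function of $(z,\mu)\in\R^2\times[0,\infty)$. It vanishes only on the rays $z=\mu z_T$, $T\in\cT$. For $\mu>0$ this is genericity, and for $\mu=0$ it holds because each side of the polygon contains only two of the points. Hence the difference is at least $c\dist(z,\mu Z)$, where $Z=\{z_T:T\in\cT\}$. Deleting all but the two leading indices, we find
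\begin{equation}\label{edge}
|\nabla\pi_m(z)|\le Ce^{-\delta\dist(z,\mu Z)},\qquad|\nabla\pi_m^T(z)|\le Ce^{-\delta|z-\mu z_T|},
\end{equation}
the second bound being the same argument for a single triangle. Near $\mu z_T$ we can delete all indices outside $T$, so that
\begin{equation}\label{vertex}
|\nabla\pi_m(z)-\nabla\pi_m^T(z)|\le Ce^{-\delta\mu}\qquad\text{for }|z-\mu z_T|\le c\mu .
\end{equation}
Use \eqref{vertex} in these discs and \eqref{edge} elsewhere, and do the same for $\pi_m^\partial$ and $\cT^\partial$. The result is
\begin{equation}\label{glue}
\Bigl|\nabla h_m(z)-\sum\nolimits_T^\pm\nabla\pi_m^T(z)\Bigr|\le Ce^{-\delta(\mu+|z|)} .
\end{equation}

Put $d(u)=\prod_{j<k}(e^{-u\cdot y_{jk}}-1)$. Proposition~\ref{p:weight} below shows that
\[
\int e^{u\cdot z}\,\nabla\pi_m^T\,d\omega=d(u)\,e^{\hbar u\cdot u/4-\mu W}B_m(T,u)
\]
for small real $u$ in an open cone, which depends on $T$ and $m$. By \eqref{edge}, the left-hand side is holomorphic for $|u|<\delta$, so the identity holds for all such complex $u$. Thus \eqref{glue} gives
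\[
d(u)\Bigl(e^{-\hbar u\cdot u/4}\int e^{u\cdot z}h_m\,d\omega-\sum\nolimits_T^\pm e^{-\mu W}B_m(T,u)\Bigr)=O(\hbar^{-1}e^{-\delta\mu}).
\]
Fix a small real $u$ with non-zero angles and with all $u\cdot y_{jk}\ne0$. Replace $u$ by $\tau u$ and apply Cauchy's formula on the circle $|\tau|=1$, where $d(\tau u)$ is bounded away from zero. With $[\tau^i]$ denoting a Laurent coefficient at $\tau=0$, we obtain
\begin{equation}\label{moments}
\int(u\cdot z)^i\,h_m\,d\omega=\sum\nolimits_T^\pm[\tau^i]\,e^{-\tau\mu W}B_m(T,\tau u)+O(\hbar^{-1}e^{-\delta\mu}),\qquad i=0,1 .
\end{equation}

\smallskip
\emph{Step 4: expansion at zero angles.} Put $a(\beta)=\frac14A_c(2\beta)$. By \eqref{Sfun}, we have $B_m(T,u)=\frac2b\sin(\pi\beta\theta_m)\prod_{l\in T}S_b(b\theta_l)$ for $m\in T$. Since $\sum\theta_l=0$ and $\sum\theta_l^3=3N_3$, formulas \eqref{Sexp} and \eqref{aprime} give
\begin{equation}\label{Bexp}
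B_m(T,\tau u)=\frac{\theta_m}{4\pi^2\beta N_3}\Bigl(\frac1{\tau^2}+\frac{\pi^2}{12}(1+\beta^2)N_2-\frac{\pi^2}6\beta^2\theta_m^2\Bigr)+\tau\,\beta a'(\beta)\,\theta_m+O(\tau^2).
\end{equation}
Insert this into \eqref{moments} with $i=0$, and use $\theta_m^3=\frac12N_2\theta_m+N_3$. The first formula in \eqref{two} becomes $\partial_\mu J=\sum_T^\pm F_T'(\mu)+O(\hbar^{-1}e^{-\delta\mu})$. Hence, for some function $A(\hbar)$,
\begin{equation}\label{poly}
J(\mu)=\sum\nolimits_T^\pm F_T(\mu)+A(\hbar)+O(\hbar^{-1}e^{-\delta\mu}).
\end{equation}

For $i=1$, the main term in \eqref{moments} is a polynomial in $\mu$ with constant term $\sum_T^\pm\beta a'(\beta)\theta_m(u)$. Both this constant term and the left-hand side of \eqref{moments} are linear in $u$, so the same description applies to $u=v_m$. The sum $\sum_{m\in T}\theta_m(v_m)$ is the trace of the identity map of $\R^2$, which is $2$. Therefore, up to an exponentially small error, $\hbar\partial_\hbar J$ is a polynomial in $\mu$ with constant term $\sum_T^\pm\beta_Ta'(\beta_T)$. Integrate over a compact interval of values of $\hbar$ and compare with \eqref{poly}. As $\beta_T$ is proportional to $\hbar$, this gives
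\begin{equation}\label{A0}
A(\hbar)=\sum\nolimits_T^\pm a(\beta_T)+A_0
\end{equation}
with $A_0$ independent of $\hbar$.

\smallskip
\emph{Step 5: $A_0=0$.} Let $\hbar\le\frac12$ and $\mu\ge1$. The classical counterpart of the integrand in \eqref{Jint} is
\[
\sum_{m\in I}(q^s_m-q^\partial_m)=\frac{e^sR}{1+e^sR},\qquad R=\sum_{m\in I}e^{\ell_m}\Big/\sum_{m\notin I}e^{\ell_m}.
\]
This function and its first two derivatives in $z$ satisfy the bound \eqref{decay}, so its Laplacian has integral zero. Apply Lemma~\ref{l:cl} in the region $|z|+|s|\le C(\mu+|\log\hbar|)$ and the decay estimates outside it. We get
\[
\hbar J(\mu)=J_0(\mu)+O\bigl(\hbar^{3/2}(\mu+|\log\hbar|)^3\bigr),
\]
where $J_0$ does not depend on $\hbar$. On the other hand, \eqref{FT}, \eqref{poly}, \eqref{A0} and \eqref{asmall} show that
\[
\hbar J(\mu)=J_1(\mu)+\hbar A_0+O(\hbar^2\mu+e^{-\delta\mu}),
\]
where $J_1$ is a polynomial which does not depend on $\hbar$. Letting $\hbar\to0$ gives $J_0-J_1=O(e^{-\delta\mu})$. Hence
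\[
\hbar A_0=O\bigl(\hbar^{3/2}(\mu+|\log\hbar|)^3+e^{-\delta\mu}\bigr).
\]
Taking $\mu=2|\log\hbar|/\delta$ and letting $\hbar\to0$, we conclude that $A_0=0$.
\end{proof}

\section{Boltzmann weights from three-term operators}\label{s:weight}

The following formula identifies the weight of a triangle with the Laplace transform of its densities. The diagonalization by the quantum dilogarithm used in the proof is standard, see \cite{FKV,KM}.

\begin{proposition}\label{p:weight}
Let $T=\{j,k,m\}$, and let $u\in\R^2$ have angles satisfying $\theta_j>0$, $\theta_k>0$ and $1+\theta_m>0$. Then
\[
\int\pi_m^T(z)\,e^{u\cdot z}\,d\omega=e^{\hbar|u|^2/4-\mu W}B_m(T,u).
\]
\end{proposition}
\begin{proof}
Put $X=\hat\ell_j-\hat\ell_k$ and $Y=\hat\ell_k-\hat\ell_m$. By gauge invariance we may subtract $\ell_m$ from the three functions. Then $P_{mm}=(1+e^Y+e^{X+Y})^{-1}$, with a form sum as in Step 1. After interchanging $j$ and $k$ if necessary, $[X,Y]=-2\pi\ii b^2$. We may therefore work in a representation where $X=2\pi bt$ and $(e^{\sigma Y}\chi)(t)=\chi(t+\ii b\sigma)$.

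Let $\Phi=1/\Phi_b(t)$. This is a unitary multiplication operator. The function $\Phi$ and its reciprocal are holomorphic and of at most exponential growth in the strip $|\im t|\le b/2$, and $|\Phi(t+\ii b/2)|^2=1+e^{2\pi bt}$ by \eqref{Phi}. Thus
\[
\|e^{Y/2}\chi\|^2+\|e^{(X+Y)/2}\chi\|^2=\|e^{Y/2}\Phi\chi\|^2
\]
for $\chi\in\cS$ and for $\chi\in\Phi^{-1}\cS$. The first space is a core for the form on the left and the second is a core for the form on the right. So the closed forms coincide, and
\[
\pi_m^T(z)=\|(1+e^Y)^{-1/2}\Phi\psi_z\|^2 .
\]

Put $\sigma=\theta_j+\theta_k\in(0,1)$. Then $\hat u+\mu W=\theta_jX+\sigma Y$, and on $\cS$
\[
(1+e^Y)^{-1/2}\,\Phi\,e^{(\theta_jX+\sigma Y)/2}\doteq\frac{e^{\sigma Y/2}}{(1+e^Y)^{1/2}}\cdot\Phi(t-\ii b\sigma/2)\,e^{\pi b\theta_jt}.
\]
This is a function of $Y$ times a function of $X$. Its squared Hilbert--Schmidt norm is
\[
\frac1{4\pi^2b^2}\int_\R\frac{e^{\sigma Y}\,dY}{1+e^Y}\cdot2\pi b\int_\R\frac{\Phi_b(t+\ii b\sigma/2)}{\Phi_b(t-\ii b\sigma/2)}\,e^{2\pi b\theta_jt}\,dt=\frac{\mathcal B(b\theta_j,b\theta_k)}{2b\sin\pi\sigma}
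\]
by \eqref{Ram}. The proposition now follows from \eqref{laplace}.
\end{proof}

\section{Examples of calculations}\label{s:ex}

\subsection{Three-term operators}
Take the vertices $v_1=(1,0)$, $v_2=(0,1)$, $v_3=(-r,-s)$ with height $0$, and the origin with height $1$. Then $J(\mu)=\log\det(1+e^\mu\rho)$ with $\rho$ as in Theorem~\ref{airy}(i). The origin has barycentric coordinates $(g_1,g_2,g_3)=(r,s,1)/\Delta$. The triangulation $\cT^\partial$ consists of one triangle, with $\beta=\hbar\Delta/2\pi$ and $F_T=0$. The triangulation $\cT$ consists of three triangles $T_i$, where $T_i$ omits $v_i$ and has $\beta=\hbar\Delta g_i/2\pi$. This gives the stated value of $\mathsf A$.

Write $u=\sum g_it_iv_i$ with $\sum g_it_i=0$. In $T_i$ the angle at the origin is $W=t_i$, and the angle at $v_j$ is $g_j(t_j-t_i)$. Hence
\[
\beta N_3=\frac{\hbar\,rs}{2\pi\Delta^2}\,t_i\prod_{j\ne i}(t_j-t_i),\qquad N_2=t_i^2+\sum_jg_j^2(t_j-t_i)^2 .
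\]
For a quadratic polynomial $f$, the sum $\sum_if(t_i)/\prod_{j\ne i}(t_j-t_i)$ is its leading coefficient. Therefore
\[
\sum_iF_{T_i}(\mu)=\frac{\Delta^2}{12\pi rs\hbar}\,\mu^3+\Bigl(\frac{\pi\Delta^2(1+g_1^2+g_2^2+g_3^2)}{24rs\hbar}-\frac{\Delta\hbar}{48\pi}\Bigr)\mu ,
\]
which proves \eqref{cubic} in case (i).

\subsection{Local $\mathbb P^2$}
For $r=s=1$ we obtain
\[
J(\mu)=\frac{3\mu^3}{4\pi\hbar}+\Bigl(\frac\pi{2\hbar}-\frac\hbar{16\pi}\Bigr)\mu+\frac{3A_c(\hbar/\pi)-A_c(3\hbar/\pi)}4+O(e^{-\delta\mu}).
\]
The constant records the subdivision of one triangle into three.

\subsection{Curves of higher genus}
Suppose that the polygon is a lattice triangle of area $\Delta/2$ and that $\cT$ consists of $\Delta$ triangles of area $1/2$. Then the constant in Theorem~\ref{main} is
\[
\tfrac14\bigl(\Delta A_c(\hbar/\pi)-A_c(\Delta\hbar/\pi)\bigr).
\]
For example, the genus two mirror curve of the resolved orbifold $\C^3/\mathbb Z_5$ studied in \cite{CGM} has vertices $(1,0)$, $(0,1)$, $(-2,-2)$, interior points $(0,0)$, $(-1,-1)$, and $\Delta=5$.

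\section{Application to $3d$ supersymmetric field theories}\label{s:abjm}

For integer $k$ and $\alpha=\alpha'=0$, the numbers $Z(N)$ of Theorem~\ref{airy}(ii) are the sphere partition functions of the $U(N)_k\times U(N)_{-k}$ ABJM theory \cite{KWY,MP}. The parameters $\alpha,\alpha'$ are imaginary masses \cite{N}. The operator $\rho^{-1}$ is not of the form \eqref{ops}, but it is described by a system with a two-dimensional $L$.

\subsection{The ABJM system}
Put $\alpha_\pm=(1\pm\alpha)/2$, $\alpha'_\pm=(1\pm\alpha')/2$ and
\[
\ell_1=\alpha_+x,\qquad\ell_2=-\alpha_-x,\qquad\ell_3=\mu-\alpha'_+p,\qquad\ell_4=\mu+\alpha'_-p .
\]
Thus $w=(0,0,1,1)$. Let $I=\{3,4\}$, and let $\pi_m$ and $\pi_m^\partial$ be the densities of
\[
L=\{\chi_1=\chi_2=\chi_3+\chi_4\},\qquad L^\partial=\{\chi_1=\chi_2,\ \chi_3+\chi_4=0\}.
\]
Define $\pi^s_m$, $h_m^s$ and $h_m$ as before. Put
\[
F=e^{\hat\ell_1}+e^{\hat\ell_2},\qquad G=(e^{-\hat\ell_3}+e^{-\hat\ell_4})^{-1},\qquad X=G^{1/2}F^{-1/2}.
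\]
The operator $X$ is Hilbert--Schmidt and $X^*X=e^\mu\rho$. We set $J=\log\det(1+X^*X)$.

Let $n_j=(e^{\hat\ell_j}F^{-1})^{1/2}$ for $j=1,2$, and $n_j=(e^{-\hat\ell_j}G)^{1/2}$ for $j=3,4$, so that $n_1^2+n_2^2=n_3^2+n_4^2=1$. We claim that
\[
V(L,\ell)=\{(n_1\chi,\,n_2\chi,\,\xi_3,\,\xi_4):\ \chi,\xi_3,\xi_4\in H,\ n_3\xi_3+n_4\xi_4=X\chi\}.
\]
Indeed, the right-hand side is closed, contains the core of $V(L,\ell)$, and is orthogonal to the core of $V(L^\perp,-\ell)$, so Lemma~\ref{l:dual} applies. The space $V(L^\partial,\ell)$ has the same description with $X$ replaced by $0$. Put $R=X^*X(1+X^*X)^{-1}$ and $R'=XX^*(1+XX^*)^{-1}$. The formula for the projection onto a graph gives
\begin{equation}\label{blocks}
P_{jj}-P_{jj}^\partial=-n_jRn_j\quad(j=1,2),\qquad P_{jj}-P^\partial_{jj}=n_jR'n_j\quad(j=3,4).
\end{equation}

\subsection{Proof of \eqref{cubic} in case (ii)}
We check the estimates on which the proof of Theorem~\ref{main} rests. Formula \eqref{Jint} follows from \eqref{blocks}, since $\partial_\mu J=\Tr R'$.

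To prove \eqref{decay}, note that $\ell_1-\ell_2=x$, $\ell_4-\ell_3=p$, and
\[
\max(\ell_1,\ell_2)-\min(\ell_3,\ell_4)\ge c|z|-\mu .
\]
If $|p|\ge|x|$, contract the larger of $\ell_3,\ell_4$ in both systems, and then delete the smaller one in $L$. If $|x|\ge|p|$, delete the smaller of $\ell_1,\ell_2$ in both systems, and then contract the larger one in $L$. In each case the two systems become equal. So $|h_m^s|\le Ce^{C\mu-\delta|z|}$ by Lemma~\ref{l:loc}. Also $|h_m^s|\le Ce^{\mu+s}$ by \eqref{blocks}. The geometric mean of these two bounds is \eqref{decay}.

Under a deformation as in Lemma~\ref{l:var}, $X$ is differentiable in the Hilbert--Schmidt norm, and
\[
\partial_tJ=\Tr(R'\,\partial_t\log G)-\Tr(R\,\partial_t\log F).
\]
The functions $\partial_t\log F$ and $\partial_t\log G$ are the sums of $n_j^2\dot\ell_j$ over $j=1,2$ and $j=3,4$ respectively. Together with \eqref{blocks}, \eqref{coh} and \eqref{decay}, this gives \eqref{Jvar}.

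Next we localize. The densities $\pi_m^\partial$ depend on $x$ alone or on $p$ alone, so $\nabla\pi_m^\partial=0$. For $L$ there are three cases.
\begin{itemize}
\item If $|p|$ is large, contraction of the larger of $\ell_3,\ell_4$ leaves the system $L^T$ with $T=\{1,2,3\}$ or $T=\{1,2,4\}$.
\item If $|x|$ is large, deletion of the smaller of $\ell_1,\ell_2$ leaves the system $\{\chi_j=\chi_3+\chi_4\}$ with $j=1$ or $j=2$. We call $T=\{j,3,4\}$ a \emph{dual} triangle.
\item If $|z|\le c\mu$, both $1$ and $2$ can be deleted by the relations $\chi_j=\chi_3+\chi_4$, and the densities become constant.
\end{itemize}
In the first two cases the remaining index has constant density. For $|z|\ge c\mu$ one of these two cases applies, with error $Ce^{-\delta|z|}$, and in the third case the error is $Ce^{-\delta\mu}$. By Lemma~\ref{l:dual}, the densities of a dual triangle are $1$ minus those of $(L^T,-\ell)$. Thus \eqref{edge}, \eqref{vertex} and \eqref{glue} hold with a sum over these four triangles, all taken with the plus sign. For a dual triangle, $B_m(T,u)$ is replaced by $-B_m(T,-u)$. In \eqref{Bexp}, this changes the sign of the terms of degree $-2$ and $0$ and preserves the term of degree $1$.

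Steps 3, 4 and 5 now apply as before; in Step 5, the function $R$ is the ratio of the classical functions $G$ and $F$. We obtain
\[
J(\mu)=F_{\{1,2,3\}}+F_{\{1,2,4\}}-F_{\{1,3,4\}}-F_{\{2,3,4\}}+\frac14\sum_TA_c(2\beta_T)+O(e^{-\delta\mu}).
\]
The four values of $\beta_T$ are $k\alpha'_+$, $k\alpha'_-$, $k\alpha_+$, $k\alpha_-$, which gives $\mathsf A$.

To evaluate the polynomial, let $u\to(0,1)$. In the first two triangles the angles are $-\alpha_-W$, $-\alpha_+W$, $W$, and $w_T=1$, so that
\[
\frac{W^3}{N_3}=\frac1{\alpha_+\alpha_-},\qquad\frac{N_2W}{N_3}=\frac{2(1-\alpha_+\alpha_-)}{\alpha_+\alpha_-}.
\]
In the dual triangles $W=-\theta_j\to0$, $(\theta_3,\theta_4)\to(-1,1)$ and $w_T=2$, so that $W^3/N_3\to0$ and $N_2W/N_3\to2$. Adding the four terms, we find
\[
\mathsf C=\frac1{8\pi^2k\,\alpha_+\alpha_-\alpha'_+\alpha'_-},\qquad\mathsf B=\frac{1-\alpha_+\alpha_--\alpha'_+\alpha'_-}{24k\,\alpha_+\alpha_-\alpha'_+\alpha'_-}+\frac k{24}.
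\]
These are the values stated in Theorem~\ref{airy}(ii). \qed

\section{Relationship to the Airy function}\label{s:airy}

It remains to deduce \eqref{ZN} from \eqref{cubic}. Let $\rho_j\ge0$ be the eigenvalues of $\rho$. The function $J(\mu)=\sum_j\log(1+e^\mu\rho_j)$ is holomorphic for $|\im\mu|<\pi$. For $|\theta|\le2$ and $t\ge0$ we have $|\log(1+te^{\ii\theta})|\le C\log(1+t)$. Hence the remainder in \eqref{cubic} is $O(|\mu|^3)$ as $\re\mu\to+\infty$ in the strip $|\im\mu|\le2$. It is exponentially small on the real axis. By the two constants theorem, applied in half-discs of radius $2$, it is exponentially small for $|\im\mu|\le1$.

Put $\phi(\mu)=\mathsf C\mu^3/3+(\mathsf B-N)\mu+\mathsf A$ and $\mu_N=\sqrt{(N-\mathsf B)/\mathsf C}$. Then $\re\phi(\mu_N+\ii\theta)=\phi(\mu_N)-\mathsf C\mu_N\theta^2$, and
\begin{align*}
Z(N)&=\frac1{2\pi}\int_{-\pi}^{\pi}\det(1+e^{\mu_N+\ii\theta}\rho)\,e^{-N(\mu_N+\ii\theta)}\,d\theta,\\
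e^{\mathsf A}\,\mathsf C^{-1/3}\Ai\bigl(\mathsf C^{-1/3}(N-\mathsf B)\bigr)&=\frac1{2\pi}\int_{\R}e^{\phi(\mu_N+\ii\theta)}\,d\theta .
\end{align*}
For $|\theta|\le1$ the integrands differ by $O(e^{\phi(\mu_N)-\delta\mu_N})$. The modulus of the determinant decreases with $|\theta|$ on $[0,\pi]$, so in both integrals the range $|\theta|\ge1$ contributes $O(e^{\phi(\mu_N)-\mathsf C\mu_N})$. By the classical asymptotics of $\Ai$, the second integral is comparable to $\mu_N^{-1/2}e^{\phi(\mu_N)}$. This proves \eqref{ZN} and completes the proof of Theorem~\ref{airy}. \qed

\appendix

\section{Special functions}

\subsection{The hyperbolic gamma function}
Put $Q=b+b^{-1}$. The function $S_b(x)$, denoted $\gamma^{(2)}(x;b,b^{-1})$ in \cite{KLV}, is the meromorphic continuation of
\[
S_b(x)=\exp\int_0^\infty\Bigl(\frac{e^{-xt}-e^{-(Q-x)t}}{(1-e^{-bt})(1-e^{-t/b})}-\frac{Q-2x}t\Bigr)\frac{dt}t,\qquad0<\re x<Q .
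\]
It has a simple pole at $0$ with residue $1/2\pi$, and
\begin{equation}\label{Sfun}
S_b(x+b^{\pm1})=2\sin(\pi b^{\pm1}x)\,S_b(x),\qquad S_b(x)\,S_b(Q-x)=1 .
\end{equation}
Near zero we have
\begin{equation}\label{Sexp}
\begin{gathered}
\log(2\pi xS_b(x))=\sigma_1x+\frac{\pi^2}{12}(b^2+b^{-2})x^2+\sigma_3x^3+O(x^4),\\
\sigma_3=-\frac13\Bigl(\zeta(3)(b^3+b^{-3})+2\sum_{m,n\ge1}\frac1{(mb+n/b)^3}\Bigr).
\end{gathered}
\end{equation}
The quadratic coefficient follows from $S_b(x)S_b(-x)=-1/(4\sin(\pi bx)\sin(\pi x/b))$, a consequence of \eqref{Sfun}. The cubic one is obtained by differentiating the integral three times and expanding the denominator in geometric series. The value of $\sigma_1$ is not needed.

\subsection{Faddeev's quantum dilogarithm}
The function
\[
\Phi_b(z)=\exp\int_{\R+\ii0}\frac{e^{-2\ii zt}\,dt}{4t\sinh(bt)\sinh(t/b)}
\]
is holomorphic and non-zero for $|\im z|<Q/2$. In closed substrips it tends to $1$ as $\re z\to-\infty$ and is asymptotic to a constant multiple of $e^{\pi\ii z^2}$ as $\re z\to+\infty$. It satisfies
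\begin{equation}\label{Phi}
\overline{\Phi_b(z)}=1/\Phi_b(\bar z),\qquad\Phi_b(z-\ii b/2)=(1+e^{2\pi bz})\,\Phi_b(z+\ii b/2).
\end{equation}
The Ramanujan integral of \cite{FKV}, which is the integral representation of the tetrahedral weight used in \cite{KLV}, gives for $0<\theta<\sigma<1$
\begin{equation}\label{Ram}
\int_\R\frac{\Phi_b(t+\ii b\sigma/2)}{\Phi_b(t-\ii b\sigma/2)}\,e^{2\pi b\theta t}\,dt=\frac{S_b(b\theta)\,S_b(b\sigma-b\theta)}{S_b(b\sigma)}=\mathcal B(b\theta,b\sigma-b\theta).
\end{equation}

\subsection{The constant map function}
Expanding the integrand of \eqref{Ac} in exponentials, we find
\[
a(\beta)=\frac14A_c(2\beta)=\frac1{4\pi^2}\Bigl(\zeta(3)\Bigl(\frac1\beta-\frac{\beta^2}2\Bigr)-\sum_{m,n\ge1}\frac{\beta^2}{n(m\beta+n)^2}\Bigr).
\]
Termwise differentiation and comparison with \eqref{Sexp} give
\begin{equation}\label{aprime}
a'(\beta)=\frac{3\sigma_3}{4\pi^2b},\qquad\beta=b^2 .
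\end{equation}
Since $\sum_{m\ge1}(m\beta+n)^{-2}\le1/(\beta n)$, we also have
\begin{equation}\label{asmall}
a(\beta)=\frac{\zeta(3)}{4\pi^2\beta}+O(\beta),\qquad\beta\to0 .
\end{equation}

\end{document}
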